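\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Navier--Stokes with an inviscid inertial range]{Stationary measures for the two-dimensional Navier--Stokes equations with an inviscid inertial range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In two-dimensional turbulence, friction acts on the largest scales, viscosity acts on the smallest, and the scales in between are left to the nonlinearity. We consider the randomly forced Navier--Stokes equations in a free-slip rectangle whose squared aspect ratio is irrational, and we remove all damping from a band of modes. We prove that a stationary measure exists, however long the band is, provided it lies above a wavenumber depending only on the rectangle. A main step is to show that all but finitely many cellular flows in the rectangle are linearly unstable for the Euler equations.
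\end{abstract}

\maketitle

\section{Introduction and Motivation}

A fluid which is stirred at one scale and damped at others can reach a statistically steady state only if the nonlinearity carries what is injected to the place where it is removed. In Kraichnan's description of two-dimensional turbulence \cite{Kr}, the transfer takes place across an inertial range in which damping plays no role. Taking this literally, one may remove the damping from the intermediate modes altogether and ask whether a steady state still exists. We answer this question for inertial ranges of any length.

To fix ideas, consider the vorticity equation
\begin{align}\label{eq:intro}
d\omega+(u\cdot\nabla\omega+A\omega)\,dt=\sigma\,dW,
\end{align}
where $u$ is the velocity, the noise acts on finitely many modes, and $A\geq0$ is diagonal in the eigenbasis of the Laplacian. Since transport conserves the enstrophy $\|\omega\|^2$,
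\begin{align*}
\frac{d}{dt}\E\|\omega\|^2=|\sigma|^2-2\E\ip{A\omega}{\omega}.
\end{align*}
When $A$ is positive definite, this identity yields a stationary measure at once \cite{KS}. When $A$ has a kernel, it does not. Every undamped eigenfunction is then a steady solution of the unforced equation, of arbitrary amplitude, and one has to rule out that the noise slowly builds up such a flow.

The unforced problem was studied by Elgindi, Hu and \v{S}ver\'ak \cite{EHS}, who classified the Euler flows on the torus having finitely many Fourier modes. The work on the stochastic problem that we know of is finite-dimensional. Williamson \cite{Wi} and Bedrossian, Blumenthal, Callis and Liss \cite{BBCL} treat generic quadratic nonlinearities, with damping on a fixed proportion of the modes. Genericity does not decide the case of the Euler nonlinearity. Bedrossian and Liss \cite{BL} give criteria based on the instability of the undamped dynamics, and verify them for Galerkin truncations of \eqref{eq:intro} with a small number of undamped modes. Herzog and Mattingly \cite{HM} allow a whole undamped range, but for a different process, in which a Galerkin system is replaced by a random composition of three-mode flows.

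Here we treat equation \eqref{eq:intro} itself, without splitting or truncation. The domain is a rectangle with free-slip walls whose squared aspect ratio is irrational. Theorem~\ref{thm:main} states that there is a threshold, depending only on the rectangle, above which the damping may be removed from \emph{any} finite set of modes. Nine forced modes suffice, and there is no smallness condition on the parameters.

Our strategy is that of \cite{HM}. Enstrophy is almost conserved on every event, so it is enough to find one event, of controlled probability, on which much of it is dissipated. In \cite{HM} this event consists of a small push from the forcing, which a single triad amplifies during a logarithmically long passage near a hyperbolic point. The use of unstable equilibria at high energy also appears in \cite{BL}. For \eqref{eq:intro} we cannot choose which triad acts, and two new arguments are needed. First, we show that all but finitely many cellular flows in the rectangle are unstable for the full linearized Euler equations (Theorem~\ref{thm:unstable}). Instabilities of particular cellular flows are known \cite{FVY,ZPS,CCDV}, but we need cells of every shape. Second, we show that a degenerate noise triggers these instabilities in logarithmic time, although infinitely many modes feed back on the unstable ones and the viscosity disappears in the high energy limit.

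Some questions remain. Our proof does not cover the square or the torus, where further steady states occur. We do not address uniqueness of the stationary measure, and our bounds are not uniform in the length of the inertial range.

\vspace{1ex}
\noindent\textbf{Paper Organization: }
Section~\ref{sec:general} contains two abstract results. In Section~\ref{sec:model} we state the main theorem and reduce it to a lower bound on the probability of a dissipative event. In Section~\ref{sec:steady} we identify the undamped Euler flows and prove that they are unstable. The lower bound is proved in Section~\ref{sec:event}. The Appendix verifies a bracket condition for the forcing.

\section{General Results on Dissipative Events and Unstable Operators}\label{sec:general}

Let $(X_n)$ be a Markov chain on a Polish space with transition operator $\mathcal P$. We begin with a variant of \cite[Proposition 2.1]{HM}.

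\begin{proposition}\label{prop:drift}
Let $V\geq1$ be measurable, $\delta\in(0,1/2]$ and $p>0$. Suppose that for each $x$ there are an event $E$ and a random variable $\Xi$ such that, $\PP_x$-almost surely,
\begin{align*}
V(X_1)\leq V(x)+\Xi-V(x)^{1-\delta}\one_E .
\end{align*}
Suppose that $\E_x\Xi\leq C$, that $\E_x|\Xi|^j\leq C_jV(x)^{j/2}$ for all $j\geq1$, and that $\PP_x(E)\geq p$ whenever $V(x)$ is large enough. Then for every integer $q\geq1$ there are $c_q,C_q'>0$ with
\begin{align}\label{eq:drift}
\mathcal PV^q-V^q\leq-c_qV^{q-\delta}+C_q' .
\end{align}
Moreover, every stationary distribution integrates all powers of $V$.
\end{proposition}

\begin{proof}
Set $\Delta=\Xi-V(x)^{1-\delta}\one_E$, so that $\E_x|\Delta|^j\leq C_j''V(x)^{j(1-\delta)}$. Expanding $(V(x)+\Delta)^q$ gives, for $V(x)$ large,
\begin{align*}
\mathcal PV^q\leq V^q+qV^{q-1}(C-pV^{1-\delta})+O(V^{q-2\delta}).
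\end{align*}
Since $\mathcal PV^q$ is bounded on sublevel sets of $V$, we obtain \eqref{eq:drift}. Summing it, we find
\[
\frac1n\sum_{j<n}\mathcal P^j(V^{q-\delta}\wedge\ell)\leq\ell\wedge \frac{V^q/n+C_q'}{c_q}.
\]
Integrate against a stationary distribution, and let first $n\to\infty$ and then $\ell\to\infty$.
\end{proof}

The second result encodes an instability in a quadratic form. The form below is the classical one \cite{DK}. What we need in addition is that, up to a multiple of the norm, it can be built from finitely many smooth vectors.

\begin{lemma}\label{lem:form}
Let $L=L_0+\mathcal K$ on a real Hilbert space, with $L_0$ skew-adjoint and $\mathcal K$ compact, and let $\mathscr E$ be a core for $L_0$. Suppose that $r>0$ is not the real part of an eigenvalue of $L$, and that some eigenvalue has real part larger than $r$. Then there is a symmetric finite rank operator $G$ with range in $\mathscr E$ such that
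\begin{align}\label{eq:form}
2\ip{(G-1)w}{(L-r)w}\geq\tfrac r2\|w\|^2,\qquad w\in\operatorname{Dom}L_0,
\end{align}
and such that $\mathcal Q(w):=\ip{Gw}{w}-\|w\|^2$ is positive for some $w\in\mathscr E$.
\end{lemma}

\begin{proof}
By Duhamel's formula, $e^{tL}-e^{tL_0}$ is compact. Hence the spectrum of $e^L$ outside the closed unit disc consists of isolated eigenvalues of finite multiplicity, and $e^{t(L-r)}$ has an exponential dichotomy. Let $\Pi_+$ and $\Pi_-$ be its unstable and stable projections. Then $\Pi_+$ is nonzero and of finite rank. Define a symmetric operator $G_0$ by
\begin{align*}
\ip{(G_0-1)w}{w}=2r\int_0^\infty\big(\|e^{-t(L-r)}\Pi_+w\|^2-\|e^{t(L-r)}\Pi_-w\|^2\big)\,dt .
\end{align*}
This form is positive on the range of $\Pi_+$. Since $e^{tL^*}e^{tL}-1$ is compact, so is $G_0$. Differentiating along $e^{t(L-r)}$ gives
\begin{align}\label{eq:G0}
2\ip{(G_0-1)w}{(L-r)w}=2r(\|\Pi_+w\|^2+\|\Pi_-w\|^2)\geq r\|w\|^2 .
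\end{align}

By \eqref{eq:G0}, the form $\ip{G_0w}{L_0w}$ is that of a compact operator. Thus $G_0$ lies in the domain of the generator of the strongly continuous group $G\mapsto e^{-tL_0}Ge^{tL_0}$ on the symmetric compact operators. The symmetric finite rank operators with range in $\operatorname{Dom}L_0$ form a dense invariant subspace of this domain, hence a core. Approximating their eigenvectors in the graph norm, we see that those with range in $\mathscr E$ also form a core. Any such $G$ close enough to $G_0$ in the graph norm of the generator has the stated properties.
\end{proof}

\section{The Navier--Stokes Equations with Undamped Modes}\label{sec:model}

\subsection{Notation}
Let $\mathcal O=(0,a)\times(0,b)$. For $k=(k_1,k_2)\in\N^2$, where $\N=\{1,2,\dots\}$, the Dirichlet eigenfunctions and eigenvalues of $-\Delta$ are
\begin{align*}
e_k=\frac2{\sqrt{ab}}\sin\frac{\pi k_1x_1}a\sin\frac{\pi k_2x_2}b,\qquad\lambda_k=\pi^2\Big(\frac{k_1^2}{a^2}+\frac{k_2^2}{b^2}\Big).
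\end{align*}
Throughout the paper \emph{we assume that $a^2/b^2$ is irrational}, so that the $\lambda_k$ are distinct. We extend functions on $\mathcal O$ to be odd in each variable, with periods $2a$ and $2b$. The norm and inner product of $L^2(\mathcal O)$ are $\|\cdot\|$ and $\ip\cdot\cdot$, and $\|\cdot\|_s$ is the periodic $H^s$ norm.

Set $K=\nabla^\perp(-\Delta)^{-1}$ and $B(v,w)=Kv\cdot\nabla w$. Then $\ip{B(v,w)}{w}=0$ and $B(e_k,e_k)=0$. With free-slip walls, the vorticity equation is
\begin{align}\label{eq:NS}
d\omega+\big(B(\omega,\omega)+A\omega\big)dt=\sigma\,dW:=\sum_{k\in\mathscr F}\sigma_ke_k\,dW_k,\qquad Ae_k=\gamma_ke_k,
\end{align}
where the $W_k$ are independent standard Brownian motions.

\begin{assumption}\label{ass}
We have $\gamma_k\geq0$ for all $k$, and there is $\nu>0$ such that $\gamma_k=\nu\lambda_k$ for all but finitely many $k$. The set $\mathscr F$ is finite and contains $\{1,2,3\}^2$, and $\sigma_k\neq0$ for $k\in\mathscr F$.
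\end{assumption}

Let $\mathscr U=\{k:\gamma_k=0\}$ be the set of \emph{undamped} modes, $P$ the orthogonal projection onto their span, and $P^\perp=1-P$. Then
\begin{align}\label{eq:A}
\|\nabla P^\perp w\|^2\leq C\ip{Aw}w,\qquad\|\nabla w\|^2\leq C\big(\ip{Aw}w+\|w\|^2\big).
\end{align}
Since $A+\nu\Delta$ has finite rank, the standard theory \cite{KS} applies. For each continuous path $W$ and each initial state in $L^2$ there is a unique global solution in $C_tL^2\cap L^2_tH^1$, and it is smooth in space at positive times. The solutions define a Feller semigroup $(\mathcal P_t)$ on $L^2$.

\subsection{Statement of the main result}
Let $V(\omega)=1+\|\omega\|^2$.

\begin{theorem}\label{thm:main}
There is $\Lambda_0=\Lambda_0(a,b)$ with the following property. Suppose that Assumption~\ref{ass} holds and that $\lambda_k>\Lambda_0$ for every $k\in\mathscr U$. Then for every $\delta\in(0,1/2]$ and integer $q\geq1$ there are $c,C>0$ such that
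\begin{align}\label{eq:mainbound}
\mathcal P_1V^q-V^q\leq-cV^{q-\delta}+C .
\end{align}
Equation \eqref{eq:NS} has a stationary measure, and every stationary measure has finite moments of all orders in $L^2$.
\end{theorem}

\begin{remark}
One may take $\mathscr U=\{k:\Lambda_0<\lambda_k\leq\Lambda_1\}$ with $\Lambda_1$ arbitrarily large. In a stationary state, the mean nonlinear transfer into each undamped and unforced mode vanishes. The mean fluxes of energy and enstrophy are therefore exactly constant across any unforced part of this band.
\end{remark}

\begin{remark}
Some damping at large scales is needed, for a classical reason. If $\lambda_k\geq\Lambda$ for all damped modes, then the energy and enstrophy balances for a stationary measure with finite second moment give $\sum\sigma_k^2/\lambda_k\leq\Lambda^{-1}\sum\sigma_k^2$. This fails when the forcing is concentrated below $\Lambda$.
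\end{remark}

The threshold $\Lambda_0$ comes from the following deterministic result. For a steady state $\Omega$, let
\[
L_\Omega w=-B(\Omega,w)-B(w,\Omega)
\]
be the linearized Euler operator on $L^2(\mathcal O)$. It is the sum of a skew-adjoint operator and a compact one.

\begin{theorem}\label{thm:unstable}
There is $\Lambda_0=\Lambda_0(a,b)$ such that, whenever $\lambda_k>\Lambda_0$, both $L_{e_k}$ and $L_{-e_k}$ have an eigenvalue with positive real part.
\end{theorem}

\subsection{Reduction to a dissipative event}
At amplitude $R$ the Euler time scale is $1/R$. The next result says that dissipation occurs with positive probability within a logarithmic multiple of this time.

\begin{theorem}\label{thm:event}
Suppose that the hypotheses of Theorem~\ref{thm:main} hold, and let $\delta\in(0,1/2]$. There are $T,R_0>0$ such that for all $R\geq R_0$ and $R/2\leq\|\omega_0\|\leq2R$,
\begin{align*}
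\PP_{\omega_0}\Big(\int_0^{t_R}\ip{A\omega}\omega\,dt\geq R^{1-\delta}\Big)\geq\frac14,\qquad t_R:=\frac{T\log R}R .
\end{align*}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By It\^o's formula,
\begin{align}\label{eq:ito}
V(\omega_t)=V(\omega_0)+|\sigma|^2t+M_t-2I_t,\qquad I_t=\int_0^t\ip{A\omega}\omega\,ds,
\end{align}
where $M_t=2\int_0^t\ip\omega{\sigma\,dW}$. The Burkholder--Davis--Gundy inequality gives $\E\sup_{t\leq1}|M_t|^j\leq C_jV(\omega_0)^{j/2}$. Let $R=\|\omega_0\|$ and $E=\{I_1\geq V(\omega_0)^{1-\delta}\}$. We claim that $\PP(E)\geq1/100$ for $R$ large.

Suppose not. By \eqref{eq:ito}, the norm $\|\omega_t\|$ then stays in $[R/2,2R]$ for $t\leq1$ with probability at least $1/2$. Consider $n=\lfloor1/t_R\rfloor$ consecutive intervals of length $t_R$, and let $N$ count those on which $I$ increases by at least $R^{1-\delta}$. Theorem~\ref{thm:event} and the Markov property give $\E N\geq n/8$. Hence $\PP(N\geq n/16)\geq1/16$. On this event
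\[
I_1\geq cR^{2-\delta}/\log R\geq V(\omega_0)^{1-\delta},
\]
which contradicts $\PP(E)<1/100$.

Proposition~\ref{prop:drift}, with $\Xi=|\sigma|^2+M_1$, now gives \eqref{eq:mainbound} and the statement about moments. By \eqref{eq:mainbound} with $q=2$ and \eqref{eq:ito}, the time averages of $\E\|\omega_t\|^2$ and $\E\ip{A\omega_t}{\omega_t}$ are bounded. By \eqref{eq:A}, so are those of $\E\|\nabla\omega_t\|^2$. The time averaged laws are thus tight in $L^2$, and the Krylov--Bogolyubov theorem provides a stationary measure.
\end{proof}

\section{The Undamped Steady States}\label{sec:steady}

We first identify the Euler flows which can avoid the damping. The following is the analogue in the rectangle of the classification in \cite{EHS}, and the proof uses the same extremal frequency idea.

\begin{lemma}\label{lem:finite}
Suppose that $\omega$ solves $\partial_t\omega+B(\omega,\omega)=0$ on an interval and stays in the span of finitely many modes. Then $\omega$ is a constant multiple of one $e_k$.
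\end{lemma}

\begin{proof}
Put $x=\pi x_1/a$ and $y=\pi x_2/b$. Write $\omega=\sum_j\omega_j(y)\sin jx$, and similarly for $\psi=(-\Delta)^{-1}\omega$. If $\omega\not\equiv0$, let $m$ be the largest index with $\omega_m\not\equiv0$, and fix a time at which $\omega_m\neq0$. The Jacobian $\{\psi,\omega\}$ is proportional to $\partial_t\omega$, so it has no $x$-frequency above $m$.

At frequency $2m$ this says that $\psi_m\omega_m'=\psi_m'\omega_m$. Hence $\omega_m=\lambda\psi_m$ for a constant $\lambda$. It follows that $\psi_m$ is a multiple of some $\sin ny$, and that $\lambda=\lambda_{(m,n)}$.

Let $g=\omega-\lambda\psi$, so that $\{\psi,g\}=\{\psi,\omega\}$. If $g\neq0$, let $j<m$ be its largest $x$-frequency. At frequency $m+j$ we obtain $m\psi_mg_j'=j\psi_m'g_j$. Thus $g_j$ is a multiple of $|\sin ny|^{j/m}$ between consecutive zeros of $\sin ny$. As $g_j$ is smooth and $0<j/m<1$, this forces $g_j=0$, a contradiction. Therefore $\omega$ is an eigenfunction at this time, and hence is steady.
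\end{proof}

The rest of the section is devoted to Theorem~\ref{thm:unstable}.

\subsection{Preliminary observations}
Fix $k=(m,n)$. From now on in this section, $x=\pi mx_1/a$ and $y=\pi nx_2/b$. In these variables,
\begin{align*}
-\lambda_k^{-1}\Delta=N:=-(1-\theta)\partial_x^2-\theta\partial_y^2,\qquad\theta=\frac{\pi^2n^2}{b^2\lambda_k}.
\end{align*}
Exchanging the coordinates if necessary, we may assume that $\theta\leq1/2$. Introduce
\begin{align*}
\psi_0=\sin x\sin y,\quad X=\cos x\sin y,\quad Y=\sin x\cos y,\quad Z=\cos x\cos y.
\end{align*}
Then $L_{e_k}$ is a nonzero real multiple of $DS$, where
\begin{align*}
D=X\partial_y-Y\partial_x,\qquad S=1-N^{-1}.
\end{align*}

We look for eigenfunctions $e^{i(\xi x+\eta y)}w$, with $w$ of period $2\pi$ in each variable and $p=(\xi,\eta)\notin\Z^2$. On $w$ the operators become
\[
D_p=D+i\eta X-i\xi Y,\qquad S_p=1-N_p^{-1},
\]
where $N_p$ multiplies the frequency $l\in\Z^2$ by $(1-\theta)(l_1+\xi)^2+\theta(l_2+\eta)^2$. In this section, inner products are complex and are averages over the torus.

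Let $\mathcal H_e$ and $\mathcal H_o$ be the spaces of $L^2$ functions whose frequencies have both components even, respectively both odd. The operator $S_p$ preserves each of them, and the skew-adjoint operator $D_p$ exchanges them. In particular, the spectrum of $D_pS_p$ on $\mathcal H_e\oplus\mathcal H_o$ is symmetric under change of sign. If $\xi=0$ we may restrict to functions even in $x$, and if $\eta=0$ to functions odd in $y$.

The following counting criterion is in the tradition of Grillakis \cite{Gr} and Jones \cite{Jo}, and of Lin \cite{Lin} for Euler flows.

\begin{lemma}\label{lem:index}
Let $\mathcal H_1$ be $\mathcal H_e$ or $\mathcal H_o$, possibly restricted by one of the symmetries above. Suppose that $S_p$ is invertible on $\mathcal H_1$ and has exactly $n_-$ negative eigenvalues there. On $\mathcal V=\{f\in\mathcal H_1:D_pf\in L^2\}$, define
\begin{align*}
q_z(f)=z\ip{S_p^{-1}f}f+\ip{S_pD_pf}{D_pf}.
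\end{align*}
If for some $z>0$ this form is negative definite on a subspace of dimension larger than $n_-$, then $D_pS_p$ has a positive eigenvalue, with an eigenfunction in the same symmetry class.
\end{lemma}

\begin{proof}
For $z>0$, the form $q_z$ is a compact perturbation of $z\|f\|^2+\|D_pf\|^2$ on $\mathcal V$. Its Morse index is therefore finite, and is locally constant near any $z$ at which $q_z$ has no kernel. If $f$ is orthogonal to the negative eigenvectors of $S_p$, then
\[
q_z(f)\geq z\|f\|^2-\|N_p^{-1/2}D_pf\|^2\geq(z-C)\|f\|^2.
\]
So the index is at most $n_-$ for large $z$. Consequently there are $z>0$ and $f\neq0$ with $D_pS_pD_pf=zS_p^{-1}f$. The function $S_p^{-1}f+z^{-1/2}D_pf$ is then an eigenfunction of $D_pS_p$ with eigenvalue $\sqrt z$.
\end{proof}

Let $\bar x$ be the $\pi$-periodic function equal to $x-\pi/2$ on $(0,\pi)$, and define $\bar y$ likewise. The vector field $D$ is tangent to the lines where these functions jump. In the sense of distributions,
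\begin{gather}\label{eq:D1}
D\bar x=-Y,\qquad D\bar y=X,\qquad D\log|\sin x|=-Z,\\
\label{eq:D2}
DX=\tfrac12\sin2y,\qquad DZ=\tfrac12(\cos2y-\cos2x).
\end{gather}
Let $\theta_*=(2-\sqrt2)/4$, so that $\theta_*(1-\theta_*)=1/8$. In the next three subsections we show that for each $\theta\in(0,1/2]$ the hypothesis of Lemma~\ref{lem:index} holds for some real $p$.

\subsection{Case 1: $1/4\leq\theta\leq1/2$}
Take $\mathcal H_1=\mathcal H_e$ and $p=h(\xi_0,\eta_0)$, where $\xi_0=\sqrt\theta$, $\eta_0=\sqrt{1-\theta}$, and $h>0$ is small. The frequency $(0,0)$ is negative for $S_p$. The only other negative frequency is $(0,-2)$, and it is negative only when $\theta=1/4$. Thus $n_-=1$ if $\theta>1/4$, and $n_-=2$ if $\theta=1/4$. Consider
\begin{align*}
f=c_0h^{-1}+c_1f_1+c_2h^{1/2}f_2,\qquad f_1=\bar x+i\log|\sin x|,\qquad f_2=\psi_0^2-\tfrac i4\bar y,
\end{align*}
with $c_2=0$ unless $\theta=1/4$. These functions form a space of dimension $n_-+1$. The error terms below are uniform over $|c_0|^2+|c_1|^2+|c_2|^2=1$.

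By \eqref{eq:D1}, $D_pf=w+O(h)$ in $L^2$, where
\begin{align*}
w=ic_0w_0-ic_1e^{-ix}\cos y-\tfrac i4c_2h^{1/2}X,\qquad w_0=\eta_0X-\xi_0Y .
\end{align*}
On the frequencies $(\pm1,\pm1)$ we have
\[
S_p=-2ih\big((1-\theta)\xi_0\partial_x+\theta\eta_0\partial_y\big)+O(h^2).
\]
Because $(1-\theta)\xi_0^2=\theta\eta_0^2$, the function $S_pw_0$ is a multiple of $\psi_0$ up to $O(h^2)$. Since $\psi_0$ is orthogonal to $X$, $Y$ and $Z$, it follows that
\begin{align}\label{eq:c1a}
\ip{S_pD_pf}{D_pf}=\ip{S_pw}w+O(h^2)=-h(1-\theta)\xi_0|c_1|^2+O(h^{3/2}).
\end{align}

We turn to $\ip{S_p^{-1}f}f$. The zero frequency contributes $-2\theta(1-\theta)|c_0|^2+O(h)$. The part of $f$ on the frequencies $(0,\pm2)$ is $-\frac14c_2h^{1/2}e^{-2iy}$, because $\bar y=-\sum_{j\geq1}j^{-1}\sin2jy$. When $\theta=1/4$, this part contributes $-|c_2|^2/(16\eta_0)+O(h)$. On the remaining frequencies $S_p^{-1}$ is bounded uniformly in $h$. Hence
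\begin{align}\label{eq:c1b}
\ip{S_p^{-1}f}f\leq-2\theta(1-\theta)|c_0|^2-\frac{|c_2|^2}{16\eta_0}+C|c_1|^2+O(h^{1/2}).
\end{align}
Take $z=\kappa h$ with $0<\kappa<(1-\theta)\xi_0/C$. By \eqref{eq:c1a} and \eqref{eq:c1b}, $q_z$ is negative definite on our space for small $h$.

\subsection{Case 2: $\theta_*\leq\theta<1/4$}
Take $p=(\xi,0)$ with $\xi>0$ small, and let $\mathcal H_1$ consist of the functions in $\mathcal H_o$ which are odd in $y$. The only negative eigenvector is $e^{-ix}\sin y$, so $n_-=1$. By \eqref{eq:D2},
\begin{align}\label{eq:c2a}
\lim_{\xi\to0}\ip{S_pD_pX}{D_pX}=\frac18\Big(1-\frac1{4\theta}\Big)<0 .
\end{align}
As a second trial function we use
\begin{align*}
f_0=e^{-i\xi\bar x}(\operatorname{sgn}\psi_0+2\psi_0)\in\mathcal H_1 .
\end{align*}
By \eqref{eq:D1}, $D_pf_0=0$. We will show that
\begin{align}\label{eq:c2b}
\ip{S_p^{-1}f_0}{f_0}=\|f_0\|^2+\ip{(N_p-1)^{-1}f_0}{f_0}<0 .
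\end{align}

First, $\|f_0\|^2=2+16/\pi^2$. For $0<x<\pi$, expand
\begin{align*}
e^{i\xi\bar x}f_0=\sum_{j\text{ odd}}g_j(\bar x)\sqrt2\sin jy,\qquad g_1=\frac{2\sqrt2}\pi+\sqrt2\cos\bar x,\qquad g_j=\frac{2\sqrt2}{\pi j}\quad(j\geq3).
\end{align*}
The term $j=1$ contributes $(1-\theta)^{-1}\ip\Phi{g_1}$ to the second summand in \eqref{eq:c2b}. Here $-\Phi''-\Phi=g_1$ on $(-\pi/2,\pi/2)$, and the values of $\Phi$ and $\Phi'$ at $\pi/2$ are $-e^{i\pi\xi}$ times those at $-\pi/2$. The solution is
\begin{align*}
\Phi=-\frac{2\sqrt2}\pi-\frac1{\sqrt2}(\bar x\sin\bar x+\cos\bar x)+t\sin\bar x .
\end{align*}
Indeed, $\Phi'$ vanishes at both ends, and $t$ can be chosen to meet the condition on $\Phi$. The functions $\cos\bar x$, $\bar x\sin\bar x$, $\cos^2\bar x$ and $\bar x\sin\bar x\cos\bar x$ have averages $2/\pi$, $2/\pi$, $1/2$ and $1/4$, and $\sin\bar x$ is orthogonal to $g_1$. Therefore
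\[
\ip\Phi{g_1}=-\frac{24}{\pi^2}-\frac34.
\]
On the term with $j\geq3$ we have $N_p-1\geq\theta(j^2-1)-2\xi$. Moreover,
\begin{align*}
\sum_{j\geq3\text{ odd}}\frac8{\pi^2j^2(j^2-1)}=\frac{10}{\pi^2}-1 .
\end{align*}
Altogether,
\begin{align*}
\limsup_{\xi\to0}\ip{S_p^{-1}f_0}{f_0}\leq2+\frac{16}{\pi^2}-\frac1{1-\theta}\Big(\frac{24}{\pi^2}+\frac34\Big)+\frac1\theta\Big(\frac{10}{\pi^2}-1\Big).
\end{align*}
The right side decreases in $\theta$. At $\theta_*$ we have $1/\theta_*=4+2\sqrt2$ and $1/(1-\theta_*)=4-2\sqrt2$, and the right side is less than $3.622-3.727+0.091<0$. This proves \eqref{eq:c2b} for small $\xi$.

Fix such a $\xi$, small enough to use \eqref{eq:c2a} as well. In the basis $(f_0,X)$, the matrix of $q_z$ has diagonal entries $-cz$ and $-c'+O(z)$ with $c,c'>0$, and off-diagonal entries $O(z)$. It is negative definite for small $z$.

\subsection{Case 3: $0<\theta<\theta_*$}
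Take $p=(0,\eta)$ with $\eta>0$ small, and let $\mathcal H_1$ consist of the functions in $\mathcal H_o$ which are even in $x$. The only negative eigenvector is $e^{-iy}\cos x$, so $n_-=1$. Let $f=c_0X+c_1Z$. The mean of $D_pf$ is $i\eta c_0/4$, and $S_p$ multiplies constants by $1-1/(\theta\eta^2)$. Using \eqref{eq:D2} for the other frequencies, we obtain
\begin{align*}
\lim_{\eta\to0}\ip{S_pD_pf}{D_pf}=\frac{|c_0|^2}8\Big(1-\frac3{4\theta}\Big)+\frac{|c_1|^2}8\Big(2-\frac1{4\theta(1-\theta)}\Big).
\end{align*}
Both coefficients are negative. So $q_z$ is negative definite on a two-dimensional space if first $\eta$ and then $z$ are taken small.

\subsection{Proof of Theorem~\ref{thm:unstable}}
Functions on $\mathcal O$ correspond to functions which are odd in $x$ and $y$, with periods $2\pi m$ and $2\pi n$. We therefore need $p\in m^{-1}\Z\times n^{-1}\Z$. The operator $DS$ commutes with both reflections. If $2\xi\notin\Z$, then $e^{i(\xi x+\eta y)}w$ and its reflection in $x$ have disjoint frequencies, so antisymmetrizing in $x$ preserves nonzero eigenfunctions. The same holds in $y$. It thus suffices to find such a $p$ for which $D_pS_p$ has an eigenvalue with positive real part, with $2\xi\notin\Z$, and with either $2\eta\notin\Z$, or $\eta=0$ and an eigenfunction odd in $y$. Both signs of $e_k$ are then covered by the symmetry of the spectrum.

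Suppose first that $\theta\in[1/100,1/2]$. The operator $D_pS_p=D_p-D_pN_p^{-1}$ is a compact perturbation of a skew-adjoint operator, so its spectrum in the open right half plane consists of isolated eigenvalues of finite multiplicity. Also, $D_pS_p-D$ is bounded and depends continuously in norm on $(\theta,p)$. The set of $(\theta,p)$ for which such an eigenvalue exists is therefore open. By Cases 1--3 and compactness, there is $\rho>0$ such that for every $\theta\in[1/100,1/2]$ this set contains $\{\theta\}\times\mathcal B$ for some disc $\mathcal B$ of radius $\rho$. In this range of $\theta$, both $m$ and $n$ tend to infinity with $\lambda_k$. So $\mathcal B$ contains a suitable $p$ once $\lambda_k$ is large.

Suppose next that $\theta<1/100$. If $\lambda_k$ is large, then $m\geq8$. Take $p=(1/m,0)$, and let $\mathcal H_1$ and $\mathcal H_2$ consist of the functions in $\mathcal H_o$ and $\mathcal H_e$, respectively, which are odd in $y$. Since $\lambda_k$ is a simple eigenvalue, $S_p$ is invertible on $\mathcal H_1$. Its negative eigenvectors there are of the form $e^{-ix}\sin jy$, with $j$ odd and $\theta(j^2-1)<1/4$. Hence
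\[
n_-\leq1+\frac1{4\sqrt\theta}.
\]
In $\mathcal H_2$, the function $\sin jy$ is a negative eigenvector whenever $j$ is even and $\theta j^2<63/64$. There are at least $0.49/\sqrt\theta-1>n_-$ such functions.

Finally, $D_p\mathcal V$ is dense in $\mathcal H_2$. Indeed, if $w\in\mathcal H_2$ is orthogonal to it, then $e^{i\xi x}w$ is invariant under the flow of $D$. The streamlines in each cell are closed curves, symmetric about the horizontal midline of the cell, whereas $e^{i\xi x}w$ is odd about that line. So $w=0$. Consequently $\ip{S_pD_pf}{D_pf}$ is negative definite on a subspace of $\mathcal V$ of dimension larger than $n_-$. Lemma~\ref{lem:index} applies with $z$ small, and the proof is complete. \qed

\section{The Probability of a Dissipative Event}\label{sec:event}

In this section we prove Theorem~\ref{thm:event}. Let $\ep=1/R$ and $v(s)=\ep\,\omega(\ep s)$. With a new standard Brownian motion $W$,
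\begin{align}\label{eq:v}
dv+\big(B(v,v)+\ep Av\big)ds=\ep^{3/2}\sigma\,dW,\qquad\tfrac12\leq\|v_0\|\leq2 .
\end{align}
Let $s_*=T|\log\ep|$, where $T\geq1$ will be chosen last. For a given $v_0$, call a path $W$ \emph{quiet} if
\begin{align*}
\int_0^{s_*}\ip{Av}v\,ds\leq\ep^\delta\qquad\text{and}\qquad\sup_{s\leq s_*}|W(s)|\leq\ep^{-1/2}.
\end{align*}
The second condition has probability tending to one. It therefore suffices to prove that
\begin{align}\label{eq:goal}
\PP(W\text{ is quiet})\leq\tfrac23
\end{align}
for all small $\ep$, uniformly in $v_0$.

Below, constants and exponents are independent of $\ep$, $T$ and $v_0$. Each statement holds for $\ep$ small enough depending on $T$, and $o(1)$ terms are uniform in $v_0$ and in the paths considered. We write $z=\ep^{3/2}\sigma W$ and $\tilde v=v-z$. For a quiet path, $z=O(\ep)$ in every Sobolev norm.

\subsection{The key lemmata}

The first lemma shows that a solution which does not dissipate stays close to one cellular flow.

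\begin{lemma}[Quiet solutions]\label{lem:quiet}
There is $\beta\in(0,1)$ with the following property. If there is a quiet path for $v_0$, then there is a steady state $\Omega=\pm\alpha e_k$, depending only on $v_0$, with $k\in\mathscr U$ and $1/4\leq\alpha\leq4$, such that for every quiet path
\begin{align}\label{eq:close}
\sup_{s\leq s_*}\|v\|\leq3,\qquad\int_0^{s_*}\|\nabla(v-\Omega)\|^2\,ds\leq\ep^\beta .
\end{align}
Moreover, $\|v(s)\|_3\leq C\ep^{-6}$ for $1/2\leq s\leq1$.
\end{lemma}

\begin{proof}
We have
\[
\frac12\frac d{ds}\|\tilde v\|^2=\ip{B(v,v)}z-\ep\ip{Av}v+\ep\ip v{Az}.
\]
The first and last terms are $O(\ep(1+\|\tilde v\|^2))$. By Gronwall's lemma, $\|v(s)\|=\|v_0\|+o(1)$ on $[0,s_*]$.

Let $x=Pv$, and let $\phi_t$ be the flow of $\dot x=-PB(x,x)$ on the range of $P$. By \eqref{eq:A}, $\int_0^{s_*}\|\nabla P^\perp v\|^2\,ds\leq C\ep^\delta$. For each fixed mode $e_l$ and $0\leq s'-s\leq1$, it follows that
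\begin{align}\label{eq:modes}
\ip{v(s')-v(s)}{e_l}+\int_s^{s'}\ip{B(x,x)}{e_l}\,dt=O(\ep^{\delta/2}).
\end{align}
Taking $l\in\mathscr U$ gives $x(s+t)=\phi_t(x(s))+O(\ep^{\delta/2})$ for $0\leq t\leq1$. Now define
\begin{align*}
F(x)=\int_0^1\!\!\int_0^1\Big\|\int_t^{t'}P^\perp B(\phi_ux,\phi_ux)\,du\Big\|^2dt\,dt' .
\end{align*}
Only finitely many modes occur in this integrand. Applying \eqref{eq:modes} to them, we find $F(x(s))\leq C\ep^\delta$ for $s\leq s_*-1$.

The function $F$ is real analytic. By Lemma~\ref{lem:finite}, its zero set $\mathcal Z$ is the union of the axes $\R e_k$, $k\in\mathscr U$, together with the origin. The \L ojasiewicz inequality \cite{BM} states that, on a compact set, $\operatorname{dist}(x,\mathcal Z)$ is bounded by a constant times a positive power of $F(x)$. Hence $\operatorname{dist}(x(s),\mathcal Z)\leq C\ep^{\beta_0}$ for some $\beta_0\in(0,\delta/2]$. The points of $\mathcal Z$ are fixed by $\phi_t$, so $x$ moves by $O(\ep^{\beta_0})$ per unit time. Let $\Omega$ be a point of $\mathcal Z$ nearest to $Pv_0$. Then $\|x-\Omega\|\leq Cs_*\ep^{\beta_0}$ on $[0,s_*]$, which gives \eqref{eq:close} with $\beta=\beta_0$. The bounds on $\alpha$ follow from \eqref{eq:close} and $\|v\|=\|v_0\|+o(1)$.

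For the last claim, product estimates and interpolation give
\[
\|B(v,v)\|_2\leq C\|v\|_{1/2}\|v\|_3\leq C(1+\|\tilde v\|_4^{7/8}).
\]
Thus $y=\|\tilde v\|_3^2$ satisfies
\[
y'\leq-c\ep\|\tilde v\|_4^2+C\ep^{-15}\leq-c'\ep y^{4/3}+C\ep^{-15}.
\]
Hence $y\leq C\ep^{-12}$ on $[1/2,1]$.
\end{proof}

We next carry the instability of $\Omega$ over to the equation linearized about a quiet solution. By Theorem~\ref{thm:unstable}, we can fix $0<r_1<r_2$ such that each operator $L_{\pm e_k}$, $k\in\mathscr U$, has an eigenvalue with real part above $r_2$, and none with real part $r_1$ or $r_2$. Let $\mathscr E$ be the span of all the modes. It is a core for the transport operator $B(e_k,\cdot)$, because the flow of $Ke_k$ preserves smooth functions.

For $\Omega=\pm\alpha e_k$, Lemma~\ref{lem:form} provides a form $\mathcal Q_1$ for $(L_{\pm e_k},r_1)$ and a form $\mathcal Q_2$ for $(L_{\pm e_k}^*,r_2)$. Only finitely many forms arise in this way. For a time-dependent $u$, write
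\begin{align*}
\mathcal L_uw=-B(u,w)-B(w,u)-\ep Aw .
\end{align*}

\begin{lemma}[Persistence of the instability]\label{lem:linear}
Suppose that $u$ satisfies \eqref{eq:close} in place of $v$, and let $\partial_sw=\mathcal L_uw$ on $[s_0,t]\subset[0,s_*]$. Then
\begin{align}\label{eq:growth}
\frac d{ds}\|w\|^2+\ep\ip{Aw}w\leq(C_0+m(s))\|w\|^2,
\end{align}
where $m\geq0$ and $\int_0^{s_*}m\,ds=o(1)$. Moreover, with $r=\alpha r_1$ and $\mathcal Q=\mathcal Q_1$,
\begin{align}\label{eq:cone}
e^{-2r(t-s_0)}\mathcal Q(w(t))\geq\mathcal Q(w(s_0))-o(1)\|w(s_0)\|^2+\frac r4\int_{s_0}^te^{-2r(s-s_0)}\|w\|^2\,ds .
\end{align}
The same estimates hold in reversed time for solutions of $-\partial_s\zeta=\mathcal L_u^*\zeta$, with $r=\alpha r_2$ and $\mathcal Q=\mathcal Q_2$.
\end{lemma}

\begin{proof}
Let $\rho=u-\Omega$ and $\vartheta=\beta/2$. We have $\|Kw\|_{L^\infty}\leq C\|w\|^{1-\vartheta}\|\nabla w\|^\vartheta$. By \eqref{eq:A} and Young's inequality,
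\begin{align*}
2|\ip{B(w,\rho)}w|\leq\ep\ip{Aw}w+\Big(\ep+C\big(\ep^{-\vartheta/2}\|\nabla\rho\|\big)^{2/(2-\vartheta)}\Big)\|w\|^2 .
\end{align*}
Let $m$ be the coefficient of $\|w\|^2$ here, plus $C(\ep+\|\nabla\rho\|)$. By \eqref{eq:close} and H\"older's inequality, $\int_0^{s_*}m\,ds=o(1)$. Since $\ip{B(u,w)}w=0$, estimate \eqref{eq:growth} follows.

The operator $G$ in $\mathcal Q$ involves finitely many modes, so
\[
|\ip{Gw}{(\mathcal L_u-L_\Omega)w}|\leq C(\ep+\|\nabla\rho\|)\|w\|^2.
\]
The same bound holds with the adjoint operators. In the derivative of $-\|w\|^2$, the damping has a favorable sign and absorbs the term $\ep\ip{Aw}w$ above. Thus \eqref{eq:form}, multiplied by $\alpha$, gives
\begin{align*}
\frac d{ds}\mathcal Q(w)\geq2r\mathcal Q(w)+\Big(\frac r2-m(s)\Big)\|w\|^2 .
\end{align*}
By \eqref{eq:growth} on intervals of length at most one,
\begin{align}\label{eq:sup}
e^{-2r(s-s_0)}\|w(s)\|^2\leq C\Big(\|w(s_0)\|^2+\int_{s_0}^se^{-2r(s'-s_0)}\|w\|^2\,ds'\Big).
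\end{align}
Integrating the differential inequality, and using \eqref{eq:sup} on the term containing $m$, we obtain \eqref{eq:cone}. The adjoint equation is treated in the same way, since $\ip{\mathcal L_u^*\zeta}\zeta=\ip{\mathcal L_u\zeta}\zeta$.
\end{proof}

The last lemma says that the noise reaches the unstable directions with polynomial strength. Its proof follows the bracket iteration of Hairer and Mattingly \cite{HM06}, with the pathwise roughness of Hairer and Pillai \cite{HP}.

Let $J=[1/2,1]$. Call $W$ \emph{$\Lambda$-regular} if its $\frac13$-H\"older norm on $J$ is at most $\Lambda$ and the following holds: for every $s\in J$, $h\in(0,1/4]$ and $\varphi\in\R^{\mathscr F}$, there is $t\in J$ with $|t-s|\leq h$ and
\begin{align}\label{eq:rough}
|\varphi\cdot(W(t)-W(s))|\geq\Lambda^{-1}h^{2/3}|\varphi| .
\end{align}
Almost every Brownian path is $\Lambda$-regular for some finite $\Lambda$; see \cite{HP} or \cite[Section 6.5]{FH}.

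\begin{lemma}[Reach of the noise]\label{lem:noise}
Fix $\Lambda,c_0>0$ and the orthogonal projection $\Pi$ onto a finite set of modes. There is $q_0>0$ with the following property. Suppose that $W$ is quiet and $\Lambda$-regular, that $-\partial_s\zeta=\mathcal L_v^*\zeta$ on $[0,1]$, and that $\|\Pi\zeta(1)\|\geq c_0\|\zeta(1)\|$. Then
\begin{align*}
\Sigma^2:=\sum_{k\in\mathscr F}\sigma_k^2\int_0^1\Big(\int_s^1\ip\zeta{e_k}\,dt\Big)^2ds\geq\ep^{2q_0}\|\zeta(1)\|^2 .
\end{align*}
\end{lemma}

\begin{proof}
Normalize $\|\zeta(1)\|=1$. By Lemma~\ref{lem:linear}, $\|\zeta\|\leq C$ on $[0,1]$. For $f\in\mathscr E$, let $g_f=\ip\zeta f$ and $f_k=B(e_k,f)+B(f,e_k)$. Then
\begin{align}\label{eq:gf}
g_f'=\ip\zeta{B(\tilde v,f)+B(f,\tilde v)+\ep Af}+\ep^{3/2}\sum_{k\in\mathscr F}\sigma_kW_k\,g_{f_k}.
\end{align}
The $H^3$ bound in Lemma~\ref{lem:quiet} gives bounds on $J$, polynomial in $\ep^{-1}$, for $\tilde v$ in $H^3$ and for $\partial_s\tilde v$ in $H^1$. By the equation for $\zeta$, the first term in \eqref{eq:gf} and the functions $g_f$, $g_{f_k}$ are therefore Lipschitz on $J$ with constant $C\ep^{-q}$, for some $q$. In particular, $g_f'$ has $\frac13$-H\"older norm at most $C\ep^{-q}$.

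Let $\mu=\sup_J|g_f|$. Interpolation gives $\sup_J|g_f'|\leq C\ep^{-q}\mu^{1/4}$. Take an increment of \eqref{eq:gf}, and apply \eqref{eq:rough} with $\varphi=(\sigma_kg_{f_k}(s))_k$. For $h\leq1/4$ we get
\begin{align*}
\ep^{3/2}h^{2/3}|g_{f_k}(s)|\leq C\ep^{-q}(\mu^{1/4}+h).
\end{align*}
Choosing $h$ comparable to $\mu^{1/4}$ yields
\begin{align}\label{eq:step}
\sup_J|g_{f_k}|\leq C\ep^{-q-3/2}\big(\sup_J|g_f|\big)^{1/12}.
\end{align}

We may assume that $\Sigma\leq1$. For $k\in\mathscr F$, the function $s\mapsto\int_s^1g_{e_k}\,dt$ has a bounded Lipschitz constant and has $L^2$ norm $O(\Sigma)$, so it is $O(\Sigma^{2/3})$ uniformly. A second interpolation gives $\sup_J|g_{e_k}|\leq C\ep^{-q}\Sigma^{1/3}$. By Lemma~\ref{lem:generate}, every mode is a linear combination of functions obtained from the forced modes by finitely many operations $f\mapsto f_k$. Iterating \eqref{eq:step}, we conclude that
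\[
c_0\leq\|\Pi\zeta(1)\|\leq C\ep^{-q'}\Sigma^\kappa
\]
for some $q',\kappa>0$. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:event}}
We compare two solutions whose noises differ by a very small amount, and show that they are unlikely to be quiet together. We may assume that a quiet path exists, and we let $\Omega=\pm\alpha e_k$ be given by Lemma~\ref{lem:quiet}.

\emph{Step 1: Choice of parameters.}
Let $\widetilde W$ be an independent copy of $W$. Choose $\Lambda$ so that the event
\begin{align*}
\mathcal G=\Big\{W\text{ is $\Lambda$-regular and }\sup_{s\leq1}|\widetilde W(s)|\leq\Lambda\Big\}
\end{align*}
has probability at least $9/10$. Let $\Pi$ be the projection onto the modes occurring in the finite rank parts of the forms $\mathcal Q_2$. There is $c_0>0$ such that $\mathcal Q_2(\zeta)>0$ implies $\|\Pi\zeta\|\geq c_0\|\zeta\|$. Let $q_0$ be given by Lemma~\ref{lem:noise}, and set
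\begin{align*}
T_1=\frac{4(q_0+1)}{r_2-r_1},\qquad s_1=T_1|\log\ep|,\qquad\tau=\ep^2e^{-3C_0s_1}.
\end{align*}
Finally, fix $T\geq T_1+1$ so large that $e^{-r_1s_*/4}\leq\tau$. Define
\begin{align*}
W'(s)=W(s)+\ep^{-3/2}\tau\int_0^{s\wedge1}\widetilde W(t)\,dt .
\end{align*}
Since $\ep^{-3/2}\tau\to0$, the Cameron--Martin theorem shows that the laws of $W$ and $W'$ are at total variation distance $o(1)$. Let $v'$ solve \eqref{eq:v} with noise $W'$ and initial state $v_0$, and put $w=v'-v$. Let $\mathcal G'$ be the event that $\mathcal G$ occurs and both $W$ and $W'$ are quiet.

\emph{Step 2: On $\mathcal G'$ the difference grows slowly.}
With $u=(v+v')/2$, we have $w(0)=0$ and
\begin{align}\label{eq:w}
\partial_sw=\mathcal L_uw+\tau\sigma\widetilde W\one_{\{s\leq1\}}=\mathcal L_vw-B(w,w)+\tau\sigma\widetilde W\one_{\{s\leq1\}}.
\end{align}
On $\mathcal G'$ the function $u$ satisfies \eqref{eq:close}. The first form of \eqref{eq:w} and the energy estimate \eqref{eq:growth} give $\|w(1)\|\leq C\tau$ and
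\begin{align}\label{eq:wrough}
\sup_{s\leq s_1}\|w\|^2+\ep\int_0^{s_1}\|\nabla w\|^2\,ds\leq C\tau^2e^{2C_0s_1}.
\end{align}
Also $\|w(s_*)\|\leq6$. Applying \eqref{eq:cone} on $[1,s_*]$, we find
\begin{align*}
\int_1^{s_*}e^{-2\alpha r_1s}\|w\|^2\,ds\leq C\big(\tau^2+e^{-2\alpha r_1s_*}\big)\leq C\tau^2 .
\end{align*}
By \eqref{eq:sup},
\begin{align}\label{eq:slow}
\|w(s_1)\|\leq C\tau e^{\alpha r_1s_1}.
\end{align}

\emph{Step 3: An adjoint solution grows faster.}
Fix $\zeta_*\in\mathscr E$ with $\mathcal Q_2(\zeta_*)>0$. Let $\zeta$ solve $-\partial_s\zeta=\mathcal L_v^*\zeta$ on $[0,s_1]$ with $\zeta(s_1)=\zeta_*$. Note that $\zeta$ depends on $W$ but not on $\widetilde W$. If $W$ is quiet, then Lemma~\ref{lem:linear} gives
\begin{align}\label{eq:zeta}
\mathcal Q_2(\zeta(1))\geq ce^{2\alpha r_2s_1},\qquad\ep\int_0^{s_1}\|\nabla\zeta\|^2\,ds\leq Ce^{2C_0s_1}.
\end{align}
Given $W$, the random variable
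\begin{align*}
\Gamma=\int_0^1\ip\zeta{\sigma\widetilde W}\,ds
\end{align*}
is a centered Gaussian with variance $\Sigma^2$. If $W$ is quiet and $\Lambda$-regular, then \eqref{eq:zeta} and Lemma~\ref{lem:noise} show that
\begin{align}\label{eq:Sigma}
\Sigma\geq c\ep^{q_0}e^{\alpha r_2s_1}.
\end{align}

\emph{Step 4: Conclusion.}
Pairing the second form of \eqref{eq:w} with $\zeta$ gives
\begin{align*}
\tau\Gamma=\ip{\zeta_*}{w(s_1)}+\int_0^{s_1}\ip\zeta{B(w,w)}\,ds .
\end{align*}
We have $|\ip\zeta{B(w,w)}|\leq C\|\nabla\zeta\|\,\|w\|\,\|\nabla w\|$. On $\mathcal G'$, the bounds \eqref{eq:wrough} and \eqref{eq:zeta} show that the integral is at most
\[
C\ep^{-1}\tau^2e^{3C_0s_1}=C\ep\tau
\]
in absolute value. Together with \eqref{eq:slow}, this gives $|\Gamma|\leq Ce^{\alpha r_1s_1}$ on $\mathcal G'$. Conditioning on $W$ and using \eqref{eq:Sigma} and $\alpha\geq1/4$, we obtain
\begin{align*}
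\PP(\mathcal G')\leq C\ep^{-q_0}e^{-\alpha(r_2-r_1)s_1}\leq C\ep .
\end{align*}
On the other hand,
\[
\PP(\mathcal G')\geq2\,\PP(W\text{ is quiet})-1-\tfrac1{10}-o(1).
\]
This proves \eqref{eq:goal}, and hence the theorem. \qed

\begin{remark}
The argument uses only the cancellation $\ip{B(v,w)}w=0$, Sobolev estimates, and pairings with a fixed finite set of modes. Theorem~\ref{thm:main} therefore also holds for every Galerkin truncation of \eqref{eq:NS} which contains this set, with the same constants in \eqref{eq:mainbound}.
\end{remark}

\section*{Appendix: The brackets generated by the forcing}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Saturating sets of modes for the rectangle go back to Rodrigues \cite{Ro}. We give a direct proof of the version used above. This is the only place where the condition $\{1,2,3\}^2\subset\mathscr F$ enters, and any finite set $\mathscr F$ satisfying the conclusion below would do equally well.

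\begin{lemma}\label{lem:generate}
Let $\mathscr V$ be the smallest linear space which contains $e_k$, and is invariant under $f\mapsto B(e_k,f)+B(f,e_k)$, for every $k\in\{1,2,3\}^2$. Then $\mathscr V$ contains every mode.
\end{lemma}

\begin{proof}
Put $x=\pi x_1/a$, $y=\pi x_2/b$ and $s_{i,j}=\sin ix\sin jy$. Since the eigenvalues are distinct, the symmetrized product of two different modes $(i,j)$ and $(i',j')$ is a nonzero multiple of
\begin{align*}
(ij'-ji')(s_{i+i',j+j'}-s_{i-i',j-j'})+(ij'+ji')(s_{i+i',j-j'}-s_{i-i',j+j'}).
\end{align*}
Let $i\geq3$, and suppose that $s_{l,j}\in\mathscr V$ for all $l\leq i$ and $j\leq3$. Pairing $(i,1)$ with $(1,1)$ gives $s_{i+1,2}\in\mathscr V$. Pairing $(i,1)$ with $(1,2)$, and $(i,2)$ with $(1,1)$, shows that $\mathscr V$ contains
\begin{align*}
(2i-1)s_{i+1,3}-(2i+1)s_{i+1,1}\qquad\text{and}\qquad(i-2)s_{i+1,3}+(i+2)s_{i+1,1}.
\end{align*}
The determinant of these coefficients is $4i^2-4\neq0$. By induction, $\mathscr V$ contains all $s_{i,j}$ with $j\leq3$. By symmetry it contains all those with $i\leq3$.

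For $i,j\geq4$ we use induction on $i+j$. If $i\neq j$, pair $(i-1,j-1)$ with $(1,1)$. If $i=j$, pair $(i-2,i-1)$ with $(2,1)$. In each case $s_{i,j}$ appears with a nonzero coefficient, and every other term has a smaller index sum.
\end{proof}

\end{document}
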